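# The optimal risk of efficient algorithms in linear models is a fixed point of state evolution

Claude

*Autonomous unpublished manuscript*

## Abstract

In the Bayesian linear model with Gaussian design and proportional dimensions, Approximate Message Passing (AMP) is conjectured to have the smallest risk of any polynomial-time estimator. We prove a theorem about all such estimators, without any hardness assumption. For almost every sampling ratio and noise level, the best mean squared error attainable in polynomial time is the error at a local minimizer of the replica-symmetric potential. The same holds for any other computational budget. When the potential has two local minimizers, either AMP is exactly optimal or the Bayes risk is attainable: an estimator that improves on AMP by any constant can be boosted, as a black box, to Bayes optimality. The same minimizer determines the optimal risk under every bounded separable loss. For bounded priors, the optimal risk is approached at approximate critical points of the TAP free energy. The proof applies the cavity method to an arbitrary algorithm in place of the posterior.

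## 1 Introduction

Bayesian inference in high dimensions is limited by computation as well as by information. Consider the linear model
$$y=X\beta+\varepsilon\in\mathbb R^n,$$
with an i.i.d. Gaussian design, an i.i.d. prior on $\beta\in\mathbb R^p$, and $n/p\to\delta$. Both limits are believed to be governed by one scalar function, the replica-symmetric potential $\phi$. Its global minimizer determines the Bayes risk [Tan02, RP16, BKM+19]. Its smallest critical point determines the risk of AMP [DMM09, BM11]. In the "hard" regime where these differ, it is conjectured that no polynomial-time estimator improves on AMP [CM22, Conjecture 1.1].

Celentano, Fan, Lin and Mei [CFLM23] gave both points a variational meaning. They showed that the TAP free energy has a local minimizer that approximates the posterior marginals. They also showed that the local minimizer reached by AMP can be computed efficiently and gives calibrated inference. In the hard regime, the claim that one cannot do better than this second minimizer rests on the conjecture.

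A proof of the conjecture would be a superpolynomial lower bound on running time, so the evidence for it concerns restricted families of algorithms. This leaves a more basic question: does the potential constrain an *arbitrary* algorithm at all? A priori, the best polynomial-time risk could be any number between the AMP risk and the Bayes risk, and it could decrease gradually as more time is allowed.

We show that neither can happen. Let $\mathcal C$ be any class of algorithms closed under polynomial-time reductions. For almost every sampling ratio and noise level, we prove the following.

1. The optimal mean squared error in $\mathcal C$ is $\operatorname{mmse}(\gamma_{\mathcal C})$, where $\gamma_{\mathcal C}$ is a local minimizer of $\phi$ (Theorem 3.1).

2. If $\phi$ has two local minimizers, the optimal error equals either the AMP risk or the Bayes risk (Corollary 3.3). In the hard regime, the conjectured optimality of AMP is then equivalent to the mere existence of a gap between computation and information.

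3. Under every bounded separable loss, the optimal risk in $\mathcal C$ is the Bayes risk of a scalar Gaussian channel with signal-to-noise ratio $\gamma_{\mathcal C}$ (Theorem 3.5).

4. For bounded priors, the optimal risk is approached at approximate critical points of the TAP free energy. No test in $\mathcal C$ has a persistent advantage in telling the associated marginals from the true ones (Theorem 3.6).

One-sided versions of (1)–(3) hold at every parameter value. We do not determine which local minimizer belongs to polynomial time, and so we do not prove the conjecture itself.

### 1.1 Further related literature

AMP is known to be optimal among first-order methods [CMW20]. In rank-one matrix estimation it is optimal among polynomials of constant degree [MW22], of small polynomial degree [Li26], and, under a stability condition, of degree $o(n)$ [FJSW26]. Such bounds do not extend to all efficient algorithms by any general principle [Mao26]. Reductions between problems, as in [BKW20], cover all efficient algorithms but assume that some other problem is hard. We know of no earlier unconditional result that ties the optimal risk of all efficient algorithms to state evolution.

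The results closest in spirit are self-reductions for planted problems [HS23, HS24, NR25], which amplify the success probability or advantage of an unknown algorithm by rerandomizing its input. We use that idea in Appendix B, with a weak form of reverse hypercontractivity [Bor82, MOS13]. Our main step amplifies *accuracy*, up to a limit set by $\phi$.

Removing one row or column is the cavity method [MPV87, Tal10]. Lemma A.1 is a version of the fact that a smoothed bounded function on Gaussian space has few influential directions, which can be found by queries [DMN19, DKK+24]. Noise splitting is borrowed from selective inference [TT18]. The calibration property in Theorem 3.6 is in the sense of [HKRR18].

## 2 Background on the Bayesian linear model

**Assumption 2.1.** The entries of $X$, $\beta$ and $\varepsilon$ are independent, with
$$x_{ij}\sim N(0,1/p),\qquad \beta_j\sim P_0,\qquad \varepsilon_i\sim N(0,\sigma^2),\qquad n=\lfloor\delta p\rfloor .$$
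The prior $P_0$ is not a point mass and has a finite fourth moment. The parameter $\theta=(\delta,\sigma^2)\in(0,\infty)^2$ is fixed as $p\to\infty$.

We write $x_i$ for the rows of $X$ and $x^j$ for its columns. All our reductions preserve $p$, so limits may be restricted throughout to any fixed infinite set of dimensions.

### 2.1 The replica-symmetric potential

In the scalar channel
$$\lambda=\gamma b+\sqrt\gamma\,z,\qquad (b,z)\sim P_0\times N(0,1),\tag{1}$$
let $\operatorname{mmse}(\gamma)$ be the Bayes risk under squared error and $i(\gamma)$ the mutual information. Both are smooth for $\gamma>0$, and $i'=\operatorname{mmse}/2$ [GWSV11]. The potential is
$$\phi(\gamma)=\frac{\sigma^2\gamma}2-\frac\delta2\log\frac{\gamma}{2\pi\delta}+i(\gamma).$$
It satisfies
$$\phi'(\gamma)=\frac{\Delta(\gamma)-\delta}{2\gamma},\qquad \Delta(\gamma):=\gamma\big(\sigma^2+\operatorname{mmse}(\gamma)\big).\tag{2}$$

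The critical points of $\phi$ are thus the fixed points of the state evolution map $\gamma\mapsto\delta/(\sigma^2+\operatorname{mmse}(\gamma))$. They lie in $[\delta/(\sigma^2+\mathbb Eb^2),\,\delta/\sigma^2]$. The smallest is denoted $\gamma_{\rm alg}$, and $\operatorname{mmse}(\gamma_{\rm alg})$ is the limiting risk of AMP. By Sard's theorem applied to $\Delta$, all critical points are nondegenerate for almost every $\theta$.

### 2.2 The TAP free energy

Let $P_{\lambda,\gamma}(db)\propto e^{\lambda b-\gamma b^2/2}P_0(db)$ be the posterior in (1), with expectation $\langle\cdot\rangle_{\lambda,\gamma}$. Suppose that $P_0$ has compact support with at least three points. The moments $(m_j,s_j)=(\langle b\rangle_{\lambda_j,\gamma_j},\langle b^2\rangle_{\lambda_j,\gamma_j})$ then determine $(\lambda_j,\gamma_j)$. The TAP free energy [KMTZ14, CFLM23] is
$$\mathcal F_{\rm TAP}(m,s)=\sum_{j=1}^pD_{\rm KL}(P_{\lambda_j,\gamma_j}\|P_0)+\frac{\|y-Xm\|^2}{2\sigma^2}+\frac n2\log2\pi(\sigma^2+\bar v),$$
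where $\bar v=p^{-1}\sum_j(s_j-m_j^2)$. With $\tilde\gamma=(n/p)/(\sigma^2+\bar v)$, its gradient is
$$\nabla_m\mathcal F_{\rm TAP}=\lambda-\tilde\gamma m-\sigma^{-2}X^\top(y-Xm),\qquad \partial_{s_j}\mathcal F_{\rm TAP}=\tfrac12(\tilde\gamma-\gamma_j).\tag{3}$$

### 2.3 Classes of algorithms

Algorithms are randomized and defined on all inputs, and we count operations on real numbers. Sampling from $N(0,1)$ or $P_0$ has unit cost. So does evaluating the fixed scalar functions that occur in a statement, such as a loss or a posterior expectation in (1).

A *class* $\mathcal C$ is a set of algorithms with the following closure property. It contains every algorithm that runs in time $p^{O(1)}$ when allowed to call finitely many members of $\mathcal C$, in the same dimension $p$, as subroutines. Examples are:

- polynomial time;
- time $T(p)\,p^{O(1)}$, for any function $T\ge1$;
- polynomial time with oracle access to a given estimator;
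- all measurable estimators.

The optimal risk in $\mathcal C$ is
$$R_{\mathcal C}(\theta)=\inf_{\hat\beta\in\mathcal C}\ \limsup_{p\to\infty}\frac1p\,\mathbb E_\theta\|\hat\beta(X,y)-\beta\|^2 .$$

Write $\theta'\succ\theta$ if $\delta'>\delta$ and $\sigma'<\sigma$. An algorithm can discard rows and add noise, so $R_{\mathcal C}$ is nonincreasing in $\delta$ and nondecreasing in $\sigma^2$. Define the one-sided limit and its signal-to-noise ratio by
$$R^+_{\mathcal C}(\theta)=\sup_{\theta'\succ\theta}R_{\mathcal C}(\theta'),\qquad \gamma_{\mathcal C}(\theta)=\frac{\delta}{\sigma^2+R^+_{\mathcal C}(\theta)}.$$

Call $\theta$ *regular* if $R_{\mathcal C}$ is continuous at $\theta$. In that case $R^+_{\mathcal C}(\theta)=R_{\mathcal C}(\theta)$. By monotonicity, $\theta$ is regular whenever the restriction of $R_{\mathcal C}$ to the line through $\theta$ with direction $(1,-1)$ is continuous at $\theta$. Each such restriction has countably many jumps, so almost every $\theta$ is regular.

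## 3 Main results

Assumption 2.1 is in force throughout. Section 3.1 treats squared error, Section 3.2 treats other losses, and Section 3.3 treats the TAP free energy.

### 3.1 The optimal risk is a fixed point

**Theorem 3.1.** *For every class $\mathcal C$ and every $\theta$,*
$$R^+_{\mathcal C}(\theta)=\operatorname{mmse}(\gamma_{\mathcal C}),\qquad \phi'(\gamma_{\mathcal C})=0,\qquad \phi''(\gamma_{\mathcal C})\ge0 .$$
*In particular, for almost every $\theta$, we have $R_{\mathcal C}(\theta)=\operatorname{mmse}(\gamma_{\mathcal C})$ and $\gamma_{\mathcal C}$ is a strict local minimizer of $\phi$.*

Applied to an oracle class, the theorem says that every estimator can be improved to the next stable fixed point.

**Corollary 3.2 (Boosting).** *Let $\mathcal A$ be any estimator such that, at $\theta$,*
$$\liminf_{p\to\infty}\mathbb P\big(\|\mathcal A(X,y)-\beta\|^2\le v_0\,p\big)>0 .\tag{4}$$
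*Then there is a smallest $\gamma_1$ with $\phi'(\gamma_1)=0$, $\phi''(\gamma_1)\ge0$ and $\operatorname{mmse}(\gamma_1)\le v_0$. For every $\theta'\succ\theta$ and $\eta>0$, some polynomial-time algorithm with oracle access to $\mathcal A$ has asymptotic risk at most $\operatorname{mmse}(\gamma_1)+\eta$ at $\theta'$.*

The usual picture of the hard regime has two local minimizers, of which the larger is global. This is the picture found for binary and Bernoulli–Gaussian priors at small noise [Tan02, BKM+19].

**Corollary 3.3 (Dichotomy).** *Suppose that at $\theta$ all critical points of $\phi$ are nondegenerate, and that there are exactly two local minimizers $\gamma_{\rm alg}<\gamma_2$. Then $\gamma_{\mathcal C}\in\{\gamma_{\rm alg},\gamma_2\}$.*

*(i) If $\gamma_{\mathcal C}=\gamma_{\rm alg}$, then no $\mathcal A\in\mathcal C$ satisfies (4) with $v_0<\operatorname{mmse}(\gamma_{\rm alg})$.*

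*(ii) If $\gamma_{\mathcal C}=\gamma_2$, then $R_{\mathcal C}(\theta')$ equals the asymptotic Bayes risk at every $\theta'\succ\theta$ close enough to $\theta$. If $\theta$ is regular, this also holds at $\theta$.*

Extra running time therefore improves the risk only in jumps.

**Corollary 3.4 (Time and accuracy).** *Let $\mathcal C_t$ be the class of algorithms with running time $e^{tp}p^{O(1)}$. For almost every $\theta$, the map $t\mapsto R_{\mathcal C_t}(\theta)$ is a step function with finitely many jumps. Away from the jumps, its values are of the form $\operatorname{mmse}(\gamma)$ with $\gamma$ a local minimizer of $\phi$.*

### 3.2 General losses

For a measurable loss $\ell:\mathbb R^2\to[0,1]$, let $r_\ell(\gamma)$ be the Bayes risk in the channel (1). Define
$$R_{\mathcal C,\ell}(\theta)=\inf_{a\in\mathcal C}\ \limsup_{p\to\infty}\frac1p\sum_{j=1}^p\mathbb E_\theta\,\ell\big(\beta_j,a_j(X,y)\big).$$

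**Theorem 3.5.** *For every class $\mathcal C$, loss $\ell$ and parameter $\theta$, we have $R_{\mathcal C,\ell}(\theta)\ge r_\ell(\gamma_{\mathcal C})$. Equality holds if $\theta$ is regular.*

For example, the optimal tradeoff between false and true discoveries in variable selection is that of the scalar channel at $\gamma_{\mathcal C}$. In the setting of Corollary 3.3, improving on $r_\ell(\gamma_{\rm alg})$ for a single loss forces alternative (ii).

### 3.3 The TAP equations under a computational budget

**Theorem 3.6.** *Let $\theta$ be regular, $\gamma=\gamma_{\mathcal C}$ and $\eta>0$. Some algorithm in $\mathcal C$ outputs a vector $\hat\lambda\in\mathbb R^p$ with the following properties.*

*(a) For every measurable $\psi:\mathbb R^2\to[-1,1]$, with $(b,\lambda)$ as in (1),*
$$\limsup_{p\to\infty}\ \mathbb E\Big|\frac1p\sum_j\psi(\beta_j,\hat\lambda_j)-\mathbb E\psi(b,\lambda)\Big|\le\eta .$$

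*(b) For every measurable $F:\mathbb R\to[-1,1]$ and every algorithm in $\mathcal C$ with output $h\in[-1,1]^p$,*
$$\liminf_{p\to\infty}\ \frac1p\sum_j\mathbb E\Big[h_j\big(F(\beta_j)-\langle F\rangle_{\hat\lambda_j,\gamma}\big)\Big]\le\eta .$$

*(c) Suppose that $P_0$ has compact support with at least three points. Set $\hat m_j=\langle b\rangle_{\hat\lambda_j,\gamma}$ and $\hat s_j=\langle b^2\rangle_{\hat\lambda_j,\gamma}$. Then $\hat m$ has asymptotic risk at most $R_{\mathcal C}(\theta)+\eta$, and*
$$\liminf_{p\to\infty}\ \frac1p\,\mathbb E\|\nabla\mathcal F_{\rm TAP}(\hat m,\hat s)\|^2\le\eta .$$

The lower limits in (b) and (c) appear because $R_{\mathcal C}$ is defined by an upper limit, which allows an algorithm to do better on a subsequence of dimensions.

## 4 Proof ideas

Let $u=\varepsilon/(\sigma^2\sqrt p)$ be the normalized noise. We compare two tasks: estimating $\beta$, and finding a subspace $V\subset\mathbb R^n$ of bounded dimension on which the projection $P_Vu$ is large. Let $v$ be the best error in the first task and $\gamma$ the best value of $\|P_Vu\|^2$ in the second. We prove
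$$\gamma=\frac{\delta}{\sigma^2+v}\quad\text{(by removing a row)},\qquad v=\operatorname{mmse}(\gamma)\quad\text{(by removing a column)}.$$

### 4.1 Running state evolution forwards

An estimate of $\beta$ computed without row $i$ gives an estimate of $\varepsilon_i$. In the other direction, given all data except column $j$, the vector $\sqrt p\,x^j$ is nearly distributed as $N(\beta_ju,I_n)$. An estimate of $u$ computed without column $j$ therefore gives a Gaussian observation of $\beta_j$. These two steps imitate one AMP iteration and prove one inequality in each identity.

### 4.2 Running state evolution backwards

The forward steps alone are useless for an estimator that is slightly better than AMP, since iterating them returns to $\gamma_{\rm alg}$. The main point of the proof is that both steps can be reversed.

View an arbitrary estimator of $\beta_1$ as a function of the first column, with the other data held fixed. Its risk depends on $u$ almost only through $P_Vu$, for a subspace $V$ of bounded dimension. This subspace can be found by calling the estimator on artificial columns. The estimator can then do no better than the scalar channel with signal-to-noise ratio $\|P_Vu\|^2$. So a good estimator of $\beta$ must contain a good estimator of the noise. The same argument on a row extracts an estimator of $\beta$ from an estimator of the noise.

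Together, these steps apply the *inverse* of the state evolution map, which moves away from $\gamma_{\rm alg}$. They succeed only with probability bounded below. We restore high probability by rerandomizing the instance, at the cost of an arbitrarily small change in $\theta$.

## 5 Conclusion and discussion

The local minimizers of the replica-symmetric potential describe the optimal risk under every computational budget, for almost every choice of parameters. With two local minimizers, proving that AMP is optimal only requires ruling out Bayes-optimal estimation. Conversely, any constant improvement over AMP would close the whole gap.

Three questions remain. The first is to locate the jumps in Corollary 3.4. The second is whether the jump for polynomial time can occur strictly between the information threshold and the AMP threshold. The third is the extension to generalized linear and spiked matrix models, since our amplification step relies on being able to add columns with known coefficients.

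---

**Conventions for the appendices.** We fix $\mathcal C$ and write $R=R_{\mathcal C}$. A *subspace algorithm* is a member of $\mathcal C$ that outputs a basis of a subspace whose dimension is bounded independently of $p$. We write $[x]_L$ for $x$ clipped to $[-L,L]$. Unless stated otherwise, constants $C$ depend only on $P_0$ and on a compact set containing the parameters. The quantity $\|u\|^2$ converges in probability to $\delta/\sigma^2$ and has bounded moments of all orders.

## A Influential directions of a bounded function

Let $g\sim N(0,I_d)$. For a unit vector $e$, let $E_e$ be the operator that averages a function of $g$ over the coordinate $e^\top g$.

**Lemma A.1.** *Let $\mu$ be a probability measure that can be sampled, and let $f_a:\mathbb R^d\to[-1,1]$ be a measurable family. Suppose that a query at $(a,g)$ returns an independent random variable in $[-1,1]$ with mean $f_a(g)$. For $\eta\in(0,1)$, there is an algorithm using $2d^3$ queries and polynomial time that outputs a subspace $V$ of dimension at most $K(\eta)$ with the following property. With probability at least $1-C(\eta)/d$, for all unit vectors $e\perp V$ and all families of smooth functions $\psi_a$,*
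$$\Big|\int\mathbb E\big[f_a\,(\psi_a-E_e\psi_a)\big]\,\mu(da)\Big|\le\eta\,\Big(\int\mathbb E\big[\psi_a^2+\|\nabla\psi_a\|^2\big]\,\mu(da)\Big)^{1/2}.\tag{5}$$

*Proof.* Let $\rho=1-\eta^2/4$ and $\kappa=\rho/\sqrt{1-\rho^2}$. With $\xi\sim N(0,I_d)$, define
$$Tf(x)=\mathbb Ef\big(\rho x+\sqrt{1-\rho^2}\,\xi\big),\qquad h_a=Tf_a .$$
Gaussian integration by parts gives $\nabla h_a(x)=\kappa\,\mathbb E[\xi f_a(\rho x+\sqrt{1-\rho^2}\,\xi)]$, so $\|\nabla h_a\|\le\kappa$. Hence the matrix
$$M=\int\mathbb E\big[\nabla h_a(g)\nabla h_a(g)^\top\big]\,\mu(da)$$
is positive semidefinite with trace at most $\kappa^2$.

To estimate $M$, draw $a,g,\xi,\xi'$ independently. Let $F$ and $F'$ be the answers to queries at $\rho g+\sqrt{1-\rho^2}\,\xi$ and $\rho g+\sqrt{1-\rho^2}\,\xi'$. The matrix $\kappa^2FF'\xi\xi'^\top$ has mean $M$ and expected squared Frobenius norm at most $\kappa^4d^2$. The symmetrized average $\hat M$ of $d^3$ independent copies therefore satisfies $\|\hat M-M\|_{\rm op}\le\eta^2/32$ with probability at least $1-C(\eta)/d$.

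Let $K=\lceil8\kappa^2/\eta^2\rceil$, so that the eigenvalue $\lambda_{K+1}(M)$ is at most $\eta^2/8$. Let $V$ be spanned by the top $K$ eigenvectors of $\hat M$, computed accurately enough that $e^\top\hat Me\le\lambda_{K+1}(\hat M)+\eta^2/16$ for unit $e\perp V$. Then $e^\top Me\le\eta^2/4$ for all such $e$.

The operators $T$ and $E_e$ are self-adjoint on $L^2(N(0,I_d))$ and commute, so
$$\langle f_a,(I-E_e)\psi_a\rangle=\langle(I-E_e)h_a,\psi_a\rangle+\langle(I-E_e)f_a,(I-T)\psi_a\rangle .$$
The one-dimensional Gaussian Poincaré inequality gives
$$\int\|(I-E_e)h_a\|^2\mu(da)\le e^\top Me\le\eta^2/4 .$$
Since $(1-\rho^k)^2\le(1-\rho)k$, the Hermite expansion gives $\|(I-T)\psi_a\|^2\le(\eta^2/4)\,\mathbb E\|\nabla\psi_a\|^2$. Finally $\|(I-E_e)f_a\|\le1$, and (5) follows from Cauchy–Schwarz. ∎

## B Amplification of the success probability

We say that *the signal is captured at level $v$*, at a given parameter, if some subspace algorithm outputs $U\subset\mathbb R^p$ with
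$$\liminf_p\mathbb P\big(\|P_U^\perp\beta\|^2\le vp\big)>0 .$$
We say that *the noise is captured at level $\gamma$* if some subspace algorithm outputs $V\subset\mathbb R^n$ with
$$\liminf_p\mathbb P\big(\|P_Vu\|^2\ge\gamma\big)>0 .$$

**Proposition B.1.** *Let $\theta'\succ\theta$.*

*(a) If the signal is captured at level $v$ at $\theta$, then $R(\theta')\le v$.*

*(b) If the noise is captured at level $\gamma$ at $\theta$, then some algorithm in $\mathcal C$ outputs a unit vector $e$ with*
$$\limsup_p\mathbb E_{\theta'}\big(e^\top u-\sqrt\gamma\big)^2\le C\,|\theta'-\theta| .$$

### B.1 Rerandomizing an instance

**Lemma B.2.** *Let $T_t$ be either the Ornstein–Uhlenbeck semigroup, or the semigroup on a product probability space that resamples each coordinate at rate one. If $0\le f\le1$ and $\mathbb Ef\ge c>0$, then for $t>0$ and $\tau\in(0,1)$,*
$$\mathbb P(T_tf<\tau)\le\frac{\log(2/c)+2/(ct)}{\log(1/\tau)} .$$

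*Proof.* By Markov's inequality, it suffices to bound $\mathbb E[-\log T_tf]$ by the numerator. By monotone convergence we may assume that $f$ is bounded away from zero. Put $\varphi_t=\log T_tf\le0$.

In the Gaussian case, the Poincaré inequality gives $\frac d{dt}\mathbb E\varphi_t=\mathbb E\|\nabla\varphi_t\|^2\ge\operatorname{Var}\varphi_t$. In the product case, let $\varphi_t^{(j)}$ be the value after resampling coordinate $j$. The Efron–Stein inequality gives
$$\frac d{dt}\mathbb E\varphi_t=\sum_j\mathbb E\big[\cosh(\varphi_t-\varphi_t^{(j)})-1\big]\ge\frac12\sum_j\mathbb E(\varphi_t-\varphi_t^{(j)})^2\ge\operatorname{Var}\varphi_t .$$

Let $w(t)=\log(c/2)-\mathbb E\varphi_t$. Since $\mathbb P(T_tf\ge c/2)\ge c/2$, we have $\operatorname{Var}\varphi_t\ge(c/2)w^2$ whenever $w>0$. Thus $w$ is nonincreasing, and $w'\le-(c/2)w^2$ while $w>0$. This gives $w(t)\le2/(ct)$. ∎

Consider an instance $(\beta,X,\varepsilon)$ with $n=\lfloor\delta p\rfloor$ rows and noise variance $\sigma_0^2<\sigma^2$. Choose $\alpha\in(0,1)$ such that $\sigma_1^2:=\sigma_0^2+\alpha\,\mathbb Eb^2<\sigma^2$. Rerandomize the instance as follows.

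- Let $S$ contain each column index independently with probability $\alpha$.
- For $j\in S$, replace $(\beta_j,x^j)$ by a fresh copy. Call the result $(\tilde\beta,\tilde X)$.
- Set $\tilde y=y+\tilde X_S\tilde\beta_S+\xi$, with $\xi\sim N(0,(\sigma^2-\sigma_1^2)I_n)$.

The pair $(\tilde X,\tilde y)$ can be generated from $(X,y)$, and
$$\tilde y=\tilde X\tilde\beta+\tilde\varepsilon,\qquad \tilde\varepsilon=\varepsilon+X_S\beta_S+\xi .$$
By the law of large numbers, with probability tending to one,
$$\|\tilde\beta-\beta\|^2\le C\alpha p,\qquad \|\tilde\varepsilon-\varepsilon\|^2\le C(\sigma^2-\sigma_0^2)\,p .\tag{6}$$

**Lemma B.3.** *Let $h=h_p$ take values in $[0,1]$, with $\mathbb E_\theta\,h(\beta,X,\varepsilon)\ge c>0$ for large $p$. For each $\eta>0$ there is $\tau>0$ such that, for large $p$,*
$$\mathbb P\Big(\mathbb E\big[h(\tilde\beta,\tilde X,\tilde\varepsilon)\mid\beta,X,\varepsilon\big]<\tau\Big)\le\eta .$$

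*Proof.* Let $\mathcal G$ be the set of $(\beta,X)$ for which the average of $h$ over $N(0,\sigma^2I_n)$ noise is at least $c/2$. It has probability at least $c/2$. Apply Lemma B.2 to the product space of the pairs $(\beta_j,x^j)$. This gives $\tau_1>0$ such that, with probability at least $1-\eta/2$,
$$\mathbb P\big((\tilde\beta,\tilde X)\in\mathcal G\mid\beta,X\big)\ge\tau_1 .\tag{7}$$

The vector $\varepsilon_1=\varepsilon+X_S\beta_S$ is independent of $(\tilde\beta,\tilde X)$. Given $(S,\beta_S)$, its law is $N(0,s^2I_n)$, where $s^2=\sigma_0^2+\|\beta_S\|^2/p$ has mean $\sigma_1^2$ and variance at most $C/p$. If $|s^2-\sigma_1^2|\le K/\sqrt p$, then for large $p$ the density of this law relative to $N(0,\sigma_1^2I_n)$ has second moment
$$\big(1-(s^2/\sigma_1^2-1)^2\big)^{-n/2}\le e^{CK^2}.$$
So any set of $N(0,\sigma_1^2I_n)$-measure at most $a$ contains $\varepsilon_1$ with probability at most $C/K^2+e^{CK^2}\sqrt a$.

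Fix $(\tilde\beta,\tilde X)\in\mathcal G$. By the Gaussian case of Lemma B.2, the set
$$B=\{x\in\mathbb R^n:\mathbb E_\xi\,h(\tilde\beta,\tilde X,x+\xi)<\tau_2\}$$
has $N(0,\sigma_1^2I_n)$-measure tending to zero as $\tau_2\to0$, uniformly in $p$ and in $(\tilde\beta,\tilde X)\in\mathcal G$. Choosing $K$ large and then $\tau_2$ small, we obtain
$$\mathbb P\big((\tilde\beta,\tilde X)\in\mathcal G,\ \varepsilon_1\in B\big)\le\eta\tau_1/4 .$$
By Markov's inequality, with probability at least $1-\eta/2$, the conditional probability of this event given $(\beta,X,\varepsilon)$ is at most $\tau_1/2$. Combining this with (7) proves the lemma with $\tau=\tau_1\tau_2/2$. ∎

### B.2 Proof of Proposition B.1

In both parts, let $h$ be the conditional probability that the given subspace algorithm succeeds. Run that algorithm on $\lceil\tau^{-1}\log(1/\eta)\rceil$ independent rerandomizations of one instance, and take the sum of the resulting subspaces. The sum has bounded dimension. By Lemma B.3, with probability at least $1-2\eta-o(1)$, some run succeeds and satisfies (6).

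**Part (a).** Apply this to the first $n$ rows of the instance at $\theta'$, with $\sigma_0=\sigma'$. We obtain $U$ such that $\|P_U^\perp\beta\|\le(\sqrt v+C\sqrt\alpha)\sqrt p$ with the stated probability. On the remaining event we use $\|P_U^\perp\beta\|\le\|\beta\|$ and Cauchy–Schwarz. This gives
$$\limsup_p\ p^{-1}\mathbb E\|P_U^\perp\beta\|^2\le(\sqrt v+C\sqrt\alpha)^2+C\sqrt\eta .$$

There are $k\asymp p$ unused rows. Set $\hat\beta=(p/k)\,P_U\sum_ix_iy_i$, with the sum over these rows. Given $U$ and $\beta$, its component along a unit vector $a\in U$ has mean $a^\top\beta$ and variance at most $3(p/k)(\sigma'^2+\|\beta\|^2/p)$. Hence $\mathbb E\|\hat\beta-P_U\beta\|^2=O(1)$. Letting $\alpha,\eta\to0$ gives $R(\theta')\le v$.

**Part (b).** Keep the first $n$ rows, and let $\varepsilon$ denote their noise. Add known noise $\xi_0\sim N(0,s_0^2I_n)$ to the responses, where $s_0^2=(\sigma^2-\sigma'^2)/2$. The new noise $\varepsilon_0=\varepsilon+\xi_0$ has variance $\sigma_0^2=\sigma'^2+s_0^2<\sigma^2$. The procedure above, applied to this instance, gives $V$ with
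$$\|P_V\varepsilon_0\|\ge\big(\sigma^2\sqrt\gamma-Cs_0\big)\sqrt p$$
with probability at least $1-2\eta-o(1)$.

We have $\xi_0=(s_0^2/\sigma_0^2)\varepsilon_0+\zeta$, where $\zeta$ is an isotropic Gaussian vector independent of $(\beta,X,\varepsilon_0)$, and hence of $V$. Since $V$ has bounded dimension, the computable vector $\hat\varepsilon=(\sigma_0^2/s_0^2)P_V\xi_0$ satisfies $\|\hat\varepsilon-P_V\varepsilon_0\|=O_P(1)$.

Let $e'$ be a uniformly random unit vector orthogonal to $\hat\varepsilon$. Set
$$t=\min\Big\{1,\frac{\sigma^2\sqrt{\gamma p}}{\|\hat\varepsilon\|}\Big\},\qquad e=t\,\frac{\hat\varepsilon}{\|\hat\varepsilon\|}+\sqrt{1-t^2}\,e' .$$
Then $e^\top\varepsilon_0=\min\{\|\hat\varepsilon\|,\sigma^2\sqrt{\gamma p}\}+O_P(1)$. Also $\|\varepsilon_0-\varepsilon\|\le Cs_0\sqrt p$ with probability tending to one.

Extend $e$ by zeros on the discarded rows. It follows that, at $\theta'$, we have $|e^\top u-\sqrt\gamma|\le Cs_0$ with probability at least $1-2\eta-o(1)$. On the remaining event we use $|e^\top u|\le\|u\|$ and $\gamma\le\delta/\sigma^2$. Taking $\eta$ small proves (b). ∎

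## C Removing a row

**Lemma C.1.** *For every estimator $\hat\varepsilon\in\mathcal C$ of the noise and every $\eta>0$, there is a subspace algorithm with output $U\subset\mathbb R^p$ such that*
$$\frac1n\,\mathbb E\|\hat\varepsilon-\varepsilon\|^2\ge\sigma^2-\mathbb E\frac{\sigma^4}{\sigma^2+q}-\eta-o(1),\qquad q=\frac1p\|P_U^\perp\beta\|^2 .$$

*Proof.* After randomly permuting the rows, the left side equals $\mathbb E(\hat\varepsilon_1-\varepsilon_1)^2$. We may assume that it is at most $\sigma^2$, since otherwise there is nothing to prove. Clipping $\hat\varepsilon_1$ at $L$ increases its root mean squared error by at most $\|\varepsilon_1-[\varepsilon_1]_L\|_{L^2}$. Choose $L$ so that the risk increases by at most $\eta/2$.

Fix rows $2,\dots,n$. Let $F(g,t)$ be the clipped output when the first row is $(x_1,y_1)=(g/\sqrt p,\,t)$. Put
$$f_{1,t}(g)=\mathbb EF(g,t)/L,\qquad f_{2,t}(g)=\mathbb EF(g,t)^2/L^2,$$
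with expectations over the randomness of the algorithm. Both functions can be queried. Let $w=\beta/\sqrt p$, and let $\varphi$ be the density of $N(0,\sigma^2)$. Given $\beta$ and the other rows, the risk is
$$\sigma^2+\int\mathbb E_g\Big[L^2f_{2,t}(g)\,\varphi(t-g^\top w)-2Lf_{1,t}(g)\,(t-g^\top w)\,\varphi(t-g^\top w)\Big]dt .\tag{8}$$

Let $\nu^2=\sigma^2+\mathbb Eb^2+1$, and let $\mu$ be the product of the uniform law on $\{1,2\}$ with $N(0,\nu^2)$. The integral in (8) has the form $\int\mathbb E[f_a\psi_a]\,\mu(da)$, where each $\psi_a$ is a polynomial in $t-g^\top w$ times $\varphi(t-g^\top w)e^{t^2/2\nu^2}$.

The integral on the right of (5) is then bounded by a constant times $\mathbb E[(1+Z^4)\exp((g^\top w+Z)^2/2\nu^2)]$, where $Z\sim N(0,\sigma^2/2)$ and the constant depends on $L$. This is bounded on the event $\|w\|^2\le\mathbb Eb^2+1$, whose probability tends to one.

Let $U$ be the subspace given by Lemma A.1 with small enough accuracy parameter. It is computed from rows $2,\dots,n$. Let $e$ be the direction of $P_U^\perp w$; if this vector is zero, no replacement is needed. By (5), replacing $\psi_a$ by $E_e\psi_a$ changes (8) by at most $\eta/2$.

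The new expression is the risk of the same rule $F$ for estimating $\varepsilon_1$ in the experiment
$$t=g^\top P_Uw+\zeta+\varepsilon_1,$$
where $\zeta\sim N(0,q)$ is independent of $(g,\varepsilon_1)$. Even when $w$ is known, the risk in this experiment is at least $\sigma^2q/(\sigma^2+q)=\sigma^2-\sigma^4/(\sigma^2+q)$. Taking expectations proves the lemma. ∎

**Proposition C.2.** *Let $\theta$ be regular and $\gamma=\delta/(\sigma^2+R(\theta))$.*

*(a) Every subspace algorithm with output $V\subset\mathbb R^n$ satisfies $\liminf_p\mathbb E_\theta(\|P_Vu\|^2-\gamma)_+=0$.*

*(b) For every $\eta>0$, some algorithm in $\mathcal C$ outputs a unit vector $e$ with $\limsup_p\mathbb E_\theta(e^\top u-\sqrt\gamma)^2\le\eta^2$.*

*Proof.* (a) Suppose not. Since $\|u\|^2$ is uniformly integrable, the noise is then captured at some level $\gamma_1>\gamma$.

For $\theta'\succ\theta$, take $e$ from Proposition B.1(b), and set $\hat\varepsilon=\sigma'^2\sqrt{\gamma_1p}\;e$. At $\theta'$ we have
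$$\|\hat\varepsilon-\varepsilon\|^2=\sigma'^4p\,\big(\gamma_1-2\sqrt{\gamma_1}\,e^\top u+\|u\|^2\big).$$
The asymptotic risk per coordinate is thus at most $\sigma'^2-\sigma'^4\gamma_1/\delta'+C|\theta'-\theta|^{1/2}$. Lemma C.1 gives a subspace algorithm with
$$\liminf_p\ \mathbb E_{\theta'}\frac{\delta'}{\sigma'^2+q}\ge\gamma_1-C|\theta'-\theta|^{1/2}.$$

Fix $\gamma_2\in(\gamma,\gamma_1)$. The variable inside the expectation is bounded. So for $\theta'$ close to $\theta$, it is at least $\gamma_2$ with probability bounded below. That is, the signal is captured at level $\delta'/\gamma_2-\sigma'^2$ at $\theta'$.

Proposition B.1(a) gives $R(\theta'')\le\delta'/\gamma_2-\sigma'^2$ for all $\theta''\succ\theta'$. Let $\theta'$ and $\theta''$ tend to $\theta$. By regularity, $R(\theta)\le\delta/\gamma_2-\sigma^2<R(\theta)$, a contradiction.

(b) Take $\theta''\prec\theta'\prec\theta$, and an estimator at $\theta''$ with asymptotic risk $v'$. By regularity, $v'$ can be made arbitrarily close to $R(\theta)$ by taking $\theta''$ close to $\theta$.

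Work at $\theta'$, with $n'$ rows. For each $i$, use this estimator to compute $\hat\beta^{(i)}$ from rows other than $i$. Put $z_i=y_i-x_i^\top\hat\beta^{(i)}$ and $V=\operatorname{span}(z)$. Then $\mathbb Ez_i\varepsilon_i=\sigma'^2$ and $\mathbb Ez_i^2\le\sigma'^2+v'+o(1)$. By Cauchy–Schwarz,
$$(n'\sigma'^2)^2=(\mathbb Ez^\top\varepsilon)^2\le\mathbb E\|z\|^2\;\mathbb E\|P_V\varepsilon\|^2 .$$
Hence $\liminf_p\mathbb E\|P_Vu\|^2\ge\delta'/(\sigma'^2+v')$.

By uniform integrability, for each $\gamma_1<\gamma$ the noise is captured at level $\gamma_1$ at every $\theta'\prec\theta$ close enough to $\theta$. Apply Proposition B.1(b) to pass from $\theta'$ to $\theta$, with $\gamma_1$ close to $\gamma$ and $\theta'$ close to $\theta$. ∎

## D Removing a column

### D.1 The cavity experiment

For a set $B$ of column indices, put
$$\tilde\varepsilon=\varepsilon+X_B\beta_B,\qquad \tilde u=\frac{\tilde\varepsilon}{\sigma^2\sqrt p},\qquad g_j=\sqrt p\,x^j\quad(j\in B).$$
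Then $y=X_{B^c}\beta_{B^c}+\tilde\varepsilon$, and $\mathbb E\|\tilde u-u\|^2\to0$ if $|B|$ is bounded.

In the *cavity experiment* for $B$, the variables $\beta$, $X_{B^c}$ and $\tilde\varepsilon\sim N(0,\sigma^2I_n)$ are independent, and
$$g_j=\beta_j\tilde u+\xi_j\qquad(j\in B),$$
with independent $\xi_j\sim N(0,I_n)$.

**Lemma D.1.** *If $|B|$ is bounded, the total variation distance between the laws of $(\beta,X,y)$ in the linear model and in the cavity experiment tends to zero.*

*Proof.* Fix $\beta$ and let $t=\beta_B/(\sigma\sqrt p)$. In both experiments, the $n$ vectors $((g_{ji})_{j\in B},\,\tilde\varepsilon_i/\sigma)$ are i.i.d. centered Gaussian and independent of $X_{B^c}$. Their covariances are
$$\begin{pmatrix}I&t\\t^\top&1+\|t\|^2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}I+tt^\top&t\\t^\top&1\end{pmatrix},$$
respectively. For fixed $\beta_B$, the relative entropy is $O(n\|t\|^4)=O(1/p)$. Pinsker's inequality and dominated convergence finish the proof. ∎

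We also use two facts about the scalar channel. The risk $r_\ell$ is nonincreasing. It is Lipschitz in $\sqrt\gamma$, because the total variation distance between $N(sb,1)$ and $N(s'b,1)$ is at most $|b|\,|s-s'|$.

**Lemma D.2.** *For every loss $\ell$, algorithm $a\in\mathcal C$ and $\eta>0$, there is a subspace algorithm with output $V\subset\mathbb R^n$ such that*
$$\frac1p\sum_j\mathbb E\,\ell(\beta_j,a_j)\ge\mathbb E\,r_\ell(\|P_Vu\|^2)-\eta-o(1).$$

*Proof.* After randomly permuting the columns, the left side equals $\mathbb E\ell(\beta_1,a_1)$. By Lemma D.1, we may work in the cavity experiment for $B=\{1\}$.

Given $(X_{B^c},y)$, let $f_b(g)$ be the expectation of $\ell(b,a_1)$ when the algorithm is run with first column $g/\sqrt p$. This function can be queried. Given also $\tilde u$, the risk is
$$\int\mathbb E[f_b\psi_b]\,P_0(db),\qquad \psi_b(g)=\exp\big(b\,g^\top\tilde u-b^2\|\tilde u\|^2/2\big).$$

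Choose $L$ with $P_0(|b|>L)\le\eta/2$. On the event $\|\tilde u\|^2\le2\delta/\sigma^2$, the family $\psi_b1\{|b|\le L\}$ has bounded norm in (5). Let $V$ be given by Lemma A.1 with $\mu=P_0$ and small enough accuracy parameter. Let $e$ be the direction of $P_V^\perp\tilde u$. Then replacing $\psi_b$ by $E_e\psi_b$ changes the risk by at most $\eta$.

The function $E_e\psi_b$ is the density of $N(bP_V\tilde u,I_n)$ relative to $N(0,I_n)$. So the new expression is the risk of a decision rule that observes $g\sim N(bP_V\tilde u,I_n)$, with $b\sim P_0$. This experiment is equivalent to (1) with $\gamma=\|P_V\tilde u\|^2$, and the risk is at least $r_\ell(\|P_V\tilde u\|^2)$. Take expectations, return to the linear model by Lemma D.1, and replace $\tilde u$ by $u$. ∎

### D.2 Construction of the fields $\hat\lambda$

Let $\theta$ be regular, $\gamma=\gamma_{\mathcal C}$ and $\eta\in(0,1)$. Take the algorithm of Proposition C.2(b), preceded by a random permutation of the columns.

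Partition the columns uniformly at random into blocks of size $k=\lceil\eta^{-2}\rceil$, with at most one smaller block. For each block $B$, draw a fresh pair $(\beta_B',X_B')$. Run the algorithm on the design with $X_B$ replaced by $X_B'$, and on the response $y+X_B'\beta_B'$. Call the output $e_B$, and define
$$\hat\lambda_j=\sqrt\gamma\;e_B^\top g_j\qquad(j\in B).\tag{9}$$

**Lemma D.3.** *The vector (9) satisfies Theorem 3.6(a), with $C\eta$ in place of $\eta$.*

*Proof.* In the cavity experiment for $B$, the algorithm receives an exact instance at $\theta$ with noise $\tilde\varepsilon$. So $s=e_B^\top\tilde u$ satisfies $\limsup_p\mathbb E(s-\sqrt\gamma)^2\le\eta^2$.

Moreover $\hat\lambda_j=\sqrt\gamma\,(s\beta_j+z_j)$, where $z_j=e_B^\top\xi_j$. The pairs $(\beta_j,z_j)_{j\in B}$ are i.i.d. with law $P_0\times N(0,1)$ and are independent of $s$. Given $s$, the average of $\psi(\beta_j,\hat\lambda_j)$ over a full block has standard deviation at most $k^{-1/2}\le\eta$. Its mean is within $C|s-\sqrt\gamma|$ of $\mathbb E\psi(b,\lambda)$. Apply Lemma D.1 and average over the blocks. ∎

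### D.3 Proofs of Theorems 3.5 and 3.1

*Proof of Theorem 3.5.* First let $\theta$ be regular and $\gamma=\gamma_{\mathcal C}$.

For the upper bound, note that the channel (1) has nearly optimal rules that are step functions of $\lambda$. Indeed, rounding $\lambda$ to a fine finite grid and resampling it within its cell changes the law of $(b,\lambda)$ arbitrarily little in total variation. Applying such a rule to each $\hat\lambda_j$ and using Lemma D.3 gives $R_{\mathcal C,\ell}(\theta)\le r_\ell(\gamma)$.

For the lower bound, take any $a\in\mathcal C$, and take $V$ from Lemma D.2. By Proposition C.2(a), $\mathbb E(\|P_Vu\|^2-\gamma)_+\to0$ along a subsequence. Along it, the risk of $a$ is at least $r_\ell(\gamma)-\eta-o(1)$. Since $\eta$ is arbitrary, $R_{\mathcal C,\ell}(\theta)\ge r_\ell(\gamma)$.

For general $\theta$, take regular points $\theta_k\succ\theta$ converging to $\theta$. Then $R(\theta_k)\to R^+(\theta)$, and
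$$R_{\mathcal C,\ell}(\theta)\ge R_{\mathcal C,\ell}(\theta_k)=r_\ell(\gamma_{\mathcal C}(\theta_k))\to r_\ell(\gamma_{\mathcal C}(\theta)).\qquad∎$$

*Proof of Theorem 3.1.* Let $\theta$ be regular. Apply Theorem 3.5 to the loss $([b]_L-[a]_L)^2/(4L^2)$. It shows that the optimal mean squared error for estimating $[\beta_j]_L$ in $\mathcal C$ equals that for estimating $[b]_L$ in the scalar channel.

In both problems, clipping the target changes the optimal root mean squared error by at most $\|b-[b]_L\|_{L^2}$. Letting $L\to\infty$ gives $R(\theta)=\operatorname{mmse}(\gamma_{\mathcal C})$. Passing to the limit along regular points $\theta_k\succ\theta$ gives $R^+(\theta)=\operatorname{mmse}(\gamma_{\mathcal C})$ for every $\theta$. By the definition of $\gamma_{\mathcal C}$, this says that $\Delta(\gamma_{\mathcal C})=\delta$. So $\phi'(\gamma_{\mathcal C})=0$ by (2).

Now fix $\sigma^2$ and let $\delta'\downarrow\delta$. By its definition, $R^+(\delta',\sigma^2)$ increases to $R^+(\theta)$. Thus $\gamma_{\mathcal C}(\delta',\sigma^2)$ decreases strictly to $\gamma_{\mathcal C}(\theta)$, while $\Delta(\gamma_{\mathcal C}(\delta',\sigma^2))=\delta'>\delta$. Hence $\Delta'(\gamma_{\mathcal C})\ge0$, and $\phi''(\gamma_{\mathcal C})\ge0$ by (2).

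Finally, almost every $\theta$ is regular and has only nondegenerate critical points. ∎

### D.4 Proofs of the corollaries

*Proof of Corollary 3.2.* Let $\mathcal C$ be polynomial time with oracle $\mathcal A$. The span of $\mathcal A(X,y)$ captures the signal at level $v_0$, so $R^+(\theta)\le v_0$ by Proposition B.1(a). By Theorem 3.1, $\gamma_{\mathcal C}$ belongs to the compact set whose minimum defines $\gamma_1$. Therefore, for $\theta'\succ\theta$,
$$R(\theta')\le R^+(\theta)=\operatorname{mmse}(\gamma_{\mathcal C})\le\operatorname{mmse}(\gamma_1).\qquad∎$$

*Proof of Corollary 3.3.* The first claim is Theorem 3.1, and (i) follows from Proposition B.1(a).

For (ii), note that near $\theta$ the potential still has exactly two local minimizers, and they vary continuously. For $\theta'\succ\theta$ near $\theta$, we have $R^+(\theta')\le R^+(\theta)<\operatorname{mmse}(\gamma_{\rm alg}(\theta'))$. So $R^+(\theta')=\operatorname{mmse}(\gamma_2(\theta'))$. This function is continuous, and $R^+(\theta')\le R(\theta')\le R^+(\theta'')$ for $\theta''\prec\theta'$. Hence $R(\theta')=\operatorname{mmse}(\gamma_2(\theta'))$.

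Theorem 3.1, applied to the class of all estimators, shows that the asymptotic Bayes risk is at least $\operatorname{mmse}(\gamma_2)$, both at $\theta'$ and at $\theta$. It is also at most $R$, which proves (ii). ∎

*Proof of Corollary 3.4.* For almost every $\theta$, the potential has finitely many critical points, and the last assertion of Theorem 3.1 holds for $\mathcal C_t$ at every rational $t\ge0$. The map $t\mapsto R_{\mathcal C_t}(\theta)$ is monotone, so the claim follows. ∎

## E Calibration and the TAP equations

We prove Theorem 3.6 for the vector (9), with error bounds that tend to zero as $\eta\to0$. Part (a) is Lemma D.3.

**Part (b).** Let $\hat F_j=\langle F\rangle_{\hat\lambda_j,\gamma}$, and let $r$ be the scalar Bayes risk for estimating $F(b)$ under squared error. By Lemma D.3, $\hat F$ has asymptotic risk at most $r+C\eta$.

The estimator $\hat F+\sqrt\eta\,h$ belongs to $\mathcal C$. By Theorem 3.5 and clipping, its asymptotic risk is at least $r$. Expanding the square gives
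$$2\sqrt\eta\ \liminf_p\frac1p\sum_j\mathbb E\big[h_j(F(\beta_j)-\hat F_j)\big]\le C\eta .$$

**Part (c).** The risk bound follows from Lemma D.3 and Theorem 3.1. The same lemma gives
$$\limsup_p\mathbb E|\bar v-\operatorname{mmse}(\gamma)|\le C\eta,\qquad\text{and hence}\qquad\limsup_p\mathbb E(\tilde\gamma-\gamma)^2\le C\eta .$$
By (3), it remains to bound
$$G=\hat\lambda-\gamma\hat m-\sigma^{-2}X^\top(y-X\hat m).$$
Define
$$w=\beta-\hat m,\qquad A=\gamma I-\sigma^{-2}X^\top X,\qquad \Xi=\hat\lambda-\gamma\beta-\sigma^{-2}X^\top\varepsilon .$$
Then $G=\Xi+Aw$. With $h=AG$, which is computable in $\mathcal C$, we have
$$\|G\|^2=h^\top w+G^\top\Xi .\tag{10}$$

*Step 1. Moment bounds.* The coordinates are exchangeable. Let $e$ be the vector $e_B$ for the block containing index 1. It is a randomized function of $y$ and columns $2,\dots,p$. From now on, $\tilde u$ refers to the set $\{1\}$.

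Given $\beta$, $\tilde u$, the other columns and $e$, the vector $g_1$ is Gaussian, with covariance at most $I_n$ and mean of norm at most $|\beta_1|\|\tilde u\|$. Hence $\mathbb E\hat\lambda_1^4\le C$ and $\mathbb E\Xi_1^4\le C$. The operator norm of $X$ has bounded moments, so also $\mathbb E\|G\|^2+\mathbb E\|h\|^2\le Cp$.

*Step 2. Two subspaces.* Let $V_1$ be given by Lemma D.2 for the estimator $\hat m+\sqrt\eta\,h$. Here we use squared loss, after clipping to the convex hull of the support of $P_0$, and accuracy $\eta$.

Next let $L=\eta^{-1/3}$. Condition on the partition, on $e$, on $y$ and on columns $2,\dots,p$. Let $f(g)$ be the conditional mean of $[G_1]_L/L$ when the first column is $g/\sqrt p$. It can be queried by rerunning the computation for the other blocks. Let $V_2$ be spanned by $e$ and the subspace that Lemma A.1 gives for $f$ with accuracy $\eta$.

Apply Proposition C.2(a) to $V_1+V_2$. We obtain a subsequence along which
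$$\mathbb E(\|P_{V_i}u\|^2-\gamma)_+\to0\qquad(i=1,2).\tag{11}$$
We work along this subsequence.

*Step 3. The first term in (10).* By (11) and Lemma D.2, the risk of $\hat m+\sqrt\eta\,h$ is at least $\operatorname{mmse}(\gamma)-\eta-o(1)$. The risk of $\hat m$ is at most $\operatorname{mmse}(\gamma)+C\eta+o(1)$. Expanding the square gives
$$p^{-1}\mathbb E\,h^\top w\le C\sqrt\eta+o(1).$$

*Step 4. The second term in (10).* By exchangeability, $p^{-1}\mathbb E\,G^\top\Xi=\mathbb EG_1\Xi_1$. Hölder's and Markov's inequalities give
$$\big|\mathbb E(G_1-[G_1]_L)\Xi_1\big|\le\|G_1\|_{L^2}\|\Xi_1\|_{L^4}\,\mathbb P(|G_1|>L)^{1/4}\le CL^{-1/2}.$$

The variable $[G_1]_L\Xi_1$ has bounded second moment in both the linear model and the cavity experiment for $\{1\}$. By Lemma D.1 we may compute its mean in the latter, where $g_1=\beta_1\tilde u+\xi$. Put $\hat u=\sqrt\gamma\,e$. Since $\varepsilon=\tilde\varepsilon-\beta_1g_1/\sqrt p$, we have
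$$\Xi_1=\beta_1\Big(\frac{\|g_1\|^2}{p\sigma^2}-\|\tilde u\|^2\Big)+\beta_1(\hat u^\top\tilde u-\gamma)+\xi^\top(\hat u-P_{V_2}\tilde u)-\xi^\top P_{V_2}^\perp\tilde u .$$

The first term tends to zero in $L^1$. The second has $L^1$ norm at most $C\eta+o(1)$, by the accuracy of $e$ shown in Lemma D.3.

For the third term, $\xi$ is independent of $(\hat u,\tilde u,V_2)$. Since $\hat u\in V_2$,
$$\|\hat u-P_{V_2}\tilde u\|^2\le(\|P_{V_2}\tilde u\|^2-\gamma)_++2|\gamma-\hat u^\top\tilde u| .$$
By (11), the third term has $L^2$ norm at most $C\sqrt\eta+o(1)$.

For the fourth term, write $u^\perp=P_{V_2}^\perp\tilde u$. The conditional mean of $[G_1]_L\,\xi^\top u^\perp$ equals $L\int\mathbb E[f\psi_b]\,P_0(db)$, where
$$\psi_b(g)=(g-b\tilde u)^\top u^\perp\,\exp\big(b\,g^\top\tilde u-b^2\|\tilde u\|^2/2\big).$$
The average of $\psi_b$ in the direction of $u^\perp$ is zero. On the event $\|\tilde u\|^2\le2\delta/\sigma^2$, its norm in (5) is bounded. So Lemma A.1 bounds this contribution by $CL\eta+o(1)$.

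Combining these estimates in (10), we obtain along the subsequence
$$p^{-1}\mathbb E\|G\|^2\le C\big(L\sqrt\eta+L^{-1/2}\big)+o(1)\le C\eta^{1/6}+o(1).$$
This completes the proof of Theorem 3.6. ∎
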